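\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}{Notation}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\HH}{\mathbb{H}^N}
\newcommand{\HB}{\overline{\mathbb{H}}{}^N}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\dis}{dist}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Psl}{PSL}

\title{A short proof that Kleinian groups of small Hausdorff dimension
are classical Schottky groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Hou's theorem that a finitely generated, torsion-free,
non-elementary Kleinian group is a classical Schottky group once the Hausdorff
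dimension of its limit set is below a universal constant $\lambda$. The Schottky
circles are found directly, by minimizing a Poincar\'e series along closed
geodesics. The proof gives $\lambda=1/50$, for every rank and in hyperbolic space
of every dimension.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Theorem}

Let $\HH$ be real hyperbolic space of dimension $N\ge2$. By a \emph{Kleinian group}
we mean a finitely generated, torsion-free, discrete subgroup $\G$ of
$\Isom(\HH)$. The main case is $N=3$ and $\G\subset\Psl(2,\mathbb{C})$. The
accumulation points of an orbit in $\partial\HH$ form the limit set $\Lambda_\G$,
whose Hausdorff dimension is written $\mathfrak{D}_\G$. If $\Lambda_\G$ has at
least three points, $\G$ is \emph{non-elementary}.

The group $\G$ is a \emph{classical Schottky group} if there are generators
$\g_1,\dots,\g_k$ and $2k$ pairwise disjoint closed round disks
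$D_i,D_i'\subset\partial\HH$ such that $\g_i$ maps the exterior of $D_i$ onto the
interior of $D_i'$. For $N=3$, allowing topological disks gives all Schottky
groups, and Marden \cite{Marden} showed that some of these are not classical. We
prove:

\begin{thm}\label{main}
Every non-elementary Kleinian group $\G\subset\Isom(\HH)$ with
$\mathfrak{D}_\G<1/50$ is a classical Schottky group.
\end{thm}

By Selberg's lemma, a finitely generated linear group has a torsion-free subgroup
of finite index. Passing to that subgroup does not change the limit set, so we
obtain:

\begin{cor}
A finitely generated, non-elementary, discrete subgroup of $\Isom(\HH)$ whose limit
set has Hausdorff dimension $<1/50$ has a classical Schottky subgroup of finite
index.
\end{cor}

For $\G\subset\Psl(2,\mathbb{C})$, with an unspecified constant in place of $1/50$,
Theorem \ref{main} is due to Hou, who treated two generators in \cite{Hou1} and
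the general case in \cite{Hou2}. It is a counterpart to the upper bounds of
Phillips--Sarnak \cite{PS} and Doyle \cite{Doyle} on $\mathfrak{D}_\G$ for
classical Schottky groups. Hou's proof is an induction on the rank, with a long
case analysis of degenerating sequences of generators. His later paper
\cite{Hou3} states the threshold $1$ for purely loxodromic subgroups of
$\Psl(2,\mathbb{C})$, and takes the theorem of \cite{Hou2} as an input.

The closest recent work is \cite{Hou4}, where Hou treats every $N$ by means of
shortest carrier graphs. His threshold there is $1/3$ for two generators, which is
better than ours, but it tends to zero as the rank grows. As far as we know, a
threshold independent of the rank is new for $N\ge4$. Both \cite{Hou2} and
\cite{Hou4} rely on knowing that $\G$ is free and convex cocompact; see
\cite{LW1,LW2} for general results of that kind. We need neither property in
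advance. Beyond elementary hyperbolic geometry, we use only the following theorem,
in which $\delta_\G$ denotes the exponent of convergence of the Poincar\'e series
$\sum_{\g\in\G}e^{-s\dis(o,\g o)}$, $o\in\HH$.

\begin{thm}[Bishop--Jones \cite{BJ}; see also \cite{Paulin}]\label{BJ}
If $\G\subset\Isom(\HH)$ is discrete and non-elementary, then $\delta_\G$ is the
Hausdorff dimension of its conical limit set. In particular
$\delta_\G\le\mathfrak{D}_\G$.
\end{thm}

\subsection{Strategy of the proof}

We construct the circles first, as boundaries of planes, and read off the
generators at the end.

\begin{itemize}
\item \emph{Necks}: Along the axis of an element of $\G$, a version of the
Poincar\'e series is periodic, so it has a minimum. We call a minimum point a neck.
Minimality forces the weight of the orbit, seen from the neck, to split evenly
between the two sides of the plane orthogonal to the axis, with very little weight
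near that plane.

\item \emph{Pairs of necks}: If two necks are far apart, their planes are disjoint.
If they are close, the axis of each crosses the plane of the other.

\item \emph{Selection}: As long as some axis crosses none of the planes chosen so
far, we add the orbit of the plane at one of its necks, taking short axes first.
The planes stay disjoint and the process stops. Some of the resulting planes bound
a classical fundamental domain.
\end{itemize}

Several ingredients come from elsewhere. Our weights are a variant of those in the
construction of Patterson \cite{Patterson} and Sullivan \cite{Sullivan}, and
Corollary \ref{shadow} is a form of Sullivan's shadow lemma. Necks were suggested
by the work of Connell, McReynolds and Wang \cite{CMW}, who apply Morse theory to
the total mass of the Patterson--Sullivan measures. Proposition \ref{classical} is
the standard spanning tree argument for free actions on trees
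\cite[\S I.3]{Serre}, which is also the last step in \cite{Hou4}.

\subsection{Organization of the paper}

Section 2 fixes notation. Section 3 defines necks and proves the one estimate on
which the rest depends. Section 4 applies it to pairs of necks. Section 5 gives a
sufficient condition for a group to be classical, and Section 6 verifies that
condition.

\section{Notations}

From now on $s=1/50$, a point $o\in\HH$ is fixed, and $\G$ is a nontrivial Kleinian
group with
\begin{equation}\label{conv}
\sum_{\g\in\G}e^{-s\dis(o,\g o)}<\infty .
\end{equation}

\begin{nota}\mbox{}
\begin{itemize}
\item $\HB=\HH\cup\partial\HH$.
\item A \emph{plane} is the closure in $\HB$ of a totally geodesic hyperplane. Thus
disjoint planes are also disjoint at infinity. Half-spaces are likewise closed in
$\HB$.
\item A geodesic line \emph{crosses} a plane $P$ if its endpoints lie in different
components of $\HB\setminus P$.
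\item A loxodromic element $\g$ has axis $\mathcal{L}_\g$ and translation length
$T_\g$.
\end{itemize}
\end{nota}

\begin{nota}
A \emph{marked point} is a point $x\in\HH$ together with an oriented geodesic line
$A_x$ through it. For a marked point $x$:
\begin{itemize}
\item $P_x$ is the plane orthogonal to $A_x$ at $x$.
\item $\tau_x(p)$ is the signed distance along $A_x$ from $x$ to the orthogonal
projection of $p\in\HH$.
\item $E_x^+=\{\tau_x>1\}$ and $E_x^-=\{\tau_x<-1\}$.
\item The \emph{model at $x$} is the Klein model of $\HB$ in the closed unit ball
of $\mathbb{R}^N$, with $x$ as origin and $A_x$ as first coordinate axis.
\end{itemize}
\end{nota}

In the model at $x$, geodesics are Euclidean chords, and a point
$p=(p_1,\dots,p_N)$ satisfies
\[
|p|=\tanh\dis(x,p),\qquad p_1=\tanh\tau_x(p).
\]
A half-space at distance $r>0$ from $x$ is a cap $\{p\cdot u\ge\tanh r\}$, where
$|u|=1$. Hence:
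\begin{equation}\label{cap}
\text{a half-space at distance $r>0$ from $x$ has Euclidean diameter }
\frac{2}{\cosh r}.
\end{equation}

\section{$\G$ Actions and Necks}

The first part of the next lemma is classical \cite{Beardon}.

\begin{lem}\label{lox}
Let $1\ne\g\in\G$. Then $\g$ is loxodromic. If $C\subset\HB$ is connected,
$\g$-invariant and meets $\HH$, then $C$ meets every plane crossed by
$\mathcal{L}_\g$.
\end{lem}

\begin{proof}
Since $\G$ is discrete and torsion-free, $\g$ fixes no point of $\HH$. If $\g$ were
parabolic, it would act on a suitable upper half-space model as a Euclidean
isometry preserving heights. Then $\cosh\dis(o,\g^no)=O(n^2)$, which contradicts
\eqref{conv} because $\sum n^{-2s}=\infty$.

For $p\in C\cap\HH$, the points $\g^np\in C$ tend to the two endpoints of
$\mathcal{L}_\g$ as $n\to\pm\infty$. So the connected set $C$ has points on both
sides of any plane crossed by $\mathcal{L}_\g$.
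\end{proof}

For a marked point $x$, give each orbit point $p\in\G o$ a weight, and sum the
weights:
\[
w_x(p)=\Bigl(e^{|\tau_x(p)|}\cosh\dis(p,A_x)\Bigr)^{-s},
\qquad
\psi(x)=\sum_{p\in\G o}w_x(p).
\]
The hyperbolic Pythagorean theorem,
$\cosh\dis(x,p)=\cosh\tau_x(p)\cosh\dis(p,A_x)$, gives
\begin{equation}\label{weight}
\cosh\dis(x,p)\le w_x(p)^{-1/s}\le2\cosh\dis(x,p).
\end{equation}
So $\psi(x)<\infty$ by \eqref{conv}. Let $\nu_x$ be the probability measure with
mass $w_x(p)/\psi(x)$ at each $p\in\G o$.

\begin{defn}[Neck]
A marked point $x$ is a \emph{neck} if $A_x$ is the axis of a nontrivial element of
$\G$, and $x$ minimizes $\psi$ among the points marked with this line.
\end{defn}

The function $\psi$ is $\G$-invariant and does not depend on the orientation of the
line. In particular $\G$ takes necks to necks. Sliding $x$ a distance $t$ along
$A_x$ changes each weight by a factor between $e^{-st}$ and $e^{st}$. So $\psi$ is
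continuous and periodic along each axis, and \emph{every axis carries a neck}.

\begin{lem}[Neck estimate]\label{neck}
If $x$ is a neck and $r>0$, then each of the sets $\{\tau_x>r\}$ and
$\{\tau_x<-r\}$ has $\nu_x$-measure at least $\frac12e^{-2sr}$. Consequently
\[
\nu_x\{|\tau_x|\le r\}\le 2sr .
\]
\end{lem}

\begin{proof}
Put $q=e^{2sr}$, $a=\nu_x\{\tau_x\le0\}$ and $b=\nu_x\{\tau_x>r\}$. Slide $x$
forward by $2r$. The weight of a point with $\tau_x=\tau$ is multiplied by
$e^{s(|\tau|-|\tau-2r|)}$. This factor equals $q^{-1}$ if $\tau\le0$, is at most
$1$ if $0<\tau\le r$, and is at most $q$ if $\tau>r$. Since $\psi$ cannot decrease,
\[
1\le q^{-1}a+(1-a-b)+qb,\qquad\text{that is,}\qquad b\ge a/q .
\]
Letting $r\to0$ gives $\nu_x\{\tau_x>0\}\ge\nu_x\{\tau_x\le0\}$, so
$\nu_x\{\tau_x>0\}\ge\frac12$. Reversing the orientation gives
$\nu_x\{\tau_x<0\}\ge\frac12$. Hence $a\ge\frac12$ and $b\ge\frac12e^{-2sr}$. The
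bound for $\{\tau_x<-r\}$ is symmetric, and the last claim follows from
$1-e^{-2sr}\le2sr$.
\end{proof}

\begin{cor}\label{shadow}
If $x,y$ are necks at distance $d$, then $\nu_x(E_y^\pm)\ge\frac12e^{-2s(d+2)}$ for
both signs.
\end{cor}

\begin{proof}
We have $\cosh\dis(x,p)\le e^d\cosh\dis(y,p)$, so \eqref{weight} gives
$w_x\ge(2e^d)^{-s}w_y$. Exchanging $x$ and $y$ and summing gives
$\psi(x)\le(2e^d)^s\psi(y)$. Hence
$\nu_x\ge(2e^d)^{-2s}\nu_y\ge e^{-2s(d+1)}\nu_y$. Finally
$\nu_y(E_y^\pm)\ge\frac12e^{-2s}$ by Lemma \ref{neck}.
\end{proof}

\section{Relations of Necks, Axes, and Planes}

\begin{lem}[Distant necks]\label{far}
If $x,y$ are necks at distance $d\ge3$, then $P_x\cap P_y=\emptyset$ and
$\dis(x,P_y)\ge d/2$.
\end{lem}

\begin{proof}
The perpendicular bisector of $x$ and $y$ bounds two half-spaces $H_x\ni x$ and
$H_y\ni y$, which cover $\HB$. It suffices to show that $P_x$ misses $H_y$. For
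then, by symmetry, $P_y$ misses $H_x$, so $P_y\subset H_y$ and both claims follow.
Put
\[
\kappa=\frac2{\cosh(d/2)},\qquad\text{so that}\qquad
\kappa<0.9\quad\text{and}\quad\kappa\le4e^{-d/2}.
\]

In the model at $y$, the half-space $H_x$ has diameter $\kappa$ by \eqref{cap},
while $E_y^+$ and $E_y^-$ are $2\tanh1>1$ apart. So one of $E_y^\pm$ misses $H_x$
and lies in $H_y$. By Corollary \ref{shadow},
\[
\nu_x(H_y)\ge\tfrac12e^{-(d+2)/25}\ge\tfrac12e^{-d/2}.
\]

Suppose that $P_x$ meets $H_y$. In the model at $x$ we have $P_x=\{p_1=0\}$, and
$H_y$ has diameter $\kappa$. So on $H_y$ we have $|p_1|\le\kappa\le\tanh2\kappa$,
where the last inequality holds on $[0,0.9]$ by concavity, as $\tanh1.8>0.9$. By
Lemma \ref{neck},
\[
\nu_x(H_y)\le\nu_x\{|\tau_x|\le2\kappa\}\le4s\kappa\le\tfrac{16}{50}e^{-d/2},
\]
a contradiction.
\end{proof}

\begin{cor}\label{bounded}
If $K\subset\HH$ is compact, then the necks $y$ with $P_y\cap K\ne\emptyset$ lie in
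a bounded subset of $\HH$.
\end{cor}

\begin{proof}
Fix a neck $x$. By Lemma \ref{far}, $\dis(x,y)\le\max\{3,\,2\dis(x,P_y)\}$.
\end{proof}

\begin{lem}[Nearby necks]\label{near}
If $x,y$ are necks at distance at most $6$, then $A_x$ crosses $P_y$, and
$\dis(y,A_x)<3/2$.
\end{lem}

\begin{proof}
By Corollary \ref{shadow} and Lemma \ref{neck},
\[
\nu_x(E_y^\pm)\ge\tfrac12e^{-0.32}=0.363\ldots,
\qquad
\nu_x\{|\tau_x|\le9\}\le0.36 .
\]
So $E_y^+$ meets one of the two half-spaces given by $\tau_x\ge9$ and
$\tau_x\le-9$. That half-space contains an endpoint $\xi$ of $A_x$, and it is at
distance at least $3$ from $y$. In the model at $y$, \eqref{cap} gives
\[
\xi_1\ge\tanh1-\frac2{\cosh3}>0.76-0.2>\frac12 .
\]
The same argument with $E_y^-$ gives an endpoint $\eta$ of $A_x$ with
$\eta_1<-\frac12$. Thus $A_x$ is the chord from $\eta$ to $\xi$, and it crosses
$P_y=\{p_1=0\}$ at some point $z$. The Euclidean projections of $\xi$ and $\eta$ to
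$\{p_1=0\}$ have norm less than $\sqrt3/2$, and $z$ is a convex combination of
them. Hence $\tanh\dis(y,z)=|z|<\sqrt3/2<0.9<\tanh(3/2)$.
\end{proof}

\begin{cor}[Short axes]\label{short}
Let $x$ be a neck on the axis of an element $g\in\G$ with $T_g\le3$. Then
$P_x\cap\g P_x=\emptyset$ for all $1\ne\g\in\G$.
\end{cor}

\begin{proof}
By Lemma \ref{far} we may assume $\dis(x,\g x)<3$. Write $A=A_x=\mathcal{L}_g$.
Every point of $A$ is within $3/2$ of one of the necks $g^mx$, $m\in\mathbb{Z}$,
all of which are marked with $A$. Consider the necks $y_n=\g g^nx$ on $\g A$. By
Lemma \ref{near}, $\dis(y_0,A)<3/2$. If $\dis(y_n,A)<3/2$, then each of $y_{n\pm1}$
is within $3+\frac32+\frac32=6$ of some $g^mx$, so $\dis(y_{n\pm1},A)<3/2$ by Lemma
\ref{near} again.

Thus all the $y_n$ stay within $3/2$ of $A$. They tend to the endpoints of $\g A$
as $n\to\pm\infty$, so $\g A=A$. The planes $P_x$ and $\g P_x$ are then orthogonal
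to $A$ at the distinct points $x$ and $\g x$, so they are disjoint.
\end{proof}

\section{Sufficient Condition for Classical Generators}

\begin{prop}\label{classical}
Let $\cP$ be a family of pairwise disjoint planes which is locally finite in $\HH$
and is a union of finitely many $\G$-orbits. If the axis of every nontrivial
element of $\G$ crosses a plane of $\cP$, then $\G$ is a classical Schottky group.
\end{prop}

\begin{proof}
Call the components of $\HH\setminus\bigcup\cP$ \emph{regions}. The dual graph
$\mathcal{T}$ has a vertex for each region and an edge for each plane. It is
connected by local finiteness, and it is a tree because each plane separates. By
Lemma \ref{lox}, no nontrivial element of $\G$ preserves a region. None preserves
an edge either, since its square would be a nontrivial element fixing a vertex. So
$\mathcal{T}\to\mathcal{T}/\G$ is a covering of a finite graph.

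Choose a spanning tree of $\mathcal{T}/\G$, and remove from $\cP$ the planes lying
over its edges. This collapses each lift of the spanning tree to a vertex. So we
may assume that $\mathcal{T}/\G$ has one vertex and $k$ loops, and that $\G$
permutes the regions simply transitively.

Fix a region $W$. It is bounded by $2k$ planes $Q_i,Q_i'$, one pair for each loop,
and $\g_iQ_i=Q_i'$ for some $\g_i\ne1$ in $\G$. Since $\g_iW\ne W$, the neighbor of
$W$ across $Q_i'$ is $\g_iW$, and its neighbor across $Q_i$ is $\g_i^{-1}W$. As
$\mathcal{T}$ is connected, the group $\langle\g_1,\dots,\g_k\rangle$ is transitive
on regions, so it equals $\G$.

Let $D_i,D_i'\subset\partial\HH$ be the closed round disks cut off by $Q_i,Q_i'$ on
the sides away from $W$. They are pairwise disjoint, because the $2k$ planes are
disjoint and all bound $W$. The element $\g_i$ takes the side of $Q_i$ containing
$W$ to the side of $Q_i'$ containing $\g_iW$. So it maps the exterior of $D_i$ onto
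the interior of $D_i'$.
\end{proof}

\section{Proof of Main Theorem}

\begin{thm}\label{main-1}
A nontrivial Kleinian group $\G$ satisfying \eqref{conv} is a classical Schottky
group.
\end{thm}

\begin{proof}
We choose necks $x_1,x_2,\dots$ so that the planes of
\[
\cP_n=\{\g P_{x_i}:\g\in\G,\ 1\le i\le n\}
\]
are pairwise disjoint, starting from $\cP_0=\emptyset$. Given $\cP_n$, call a
nontrivial element of $\G$ \emph{uncut} if its axis crosses no plane of $\cP_n$. If
no element is uncut, stop. Otherwise choose an uncut element $g$, \emph{with
$T_g\le3$ if possible}, and let $x=x_{n+1}$ be a neck on its axis.

\medskip
\emph{The new planes miss the old ones.} The axis $A_x$ crosses no plane of
$\cP_n$, so Lemma \ref{near} gives
\begin{equation}\label{sep}
\dis(x_{n+1},\g x_i)>6\qquad\text{for all }\g\in\G,\ i\le n .
\end{equation}
By Lemma \ref{far}, $P_x$ misses every plane of $\cP_n$. Since $\cP_n$ is
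$\G$-invariant, so does every translate of $P_x$.

\medskip
\emph{The new planes miss each other.} Suppose that $P_x$ meets $\g P_x$ for some
$\g\ne1$. By Lemma \ref{far}, $T_\g\le\dis(x,\g x)<3$. The set
$\bigcup_{m\in\mathbb{Z}}\g^mP_x$ is connected and $\g$-invariant, and it misses
every plane of $\cP_n$. So $\g$ is uncut, by Lemma \ref{lox}. Our rule for choosing
$g$ therefore gave $T_g\le3$, and this contradicts Corollary \ref{short}.

\medskip
\emph{The process stops.} Let $K$ be the union of the geodesic segments joining $o$
to its images under a finite generating set of $\G$. Then $K$ is compact, and
$\G K$ is connected and $\G$-invariant. Each plane $P_{x_i}$ is crossed by the axis
$A_{x_i}$, so it meets $\G K$ by Lemma \ref{lox}. Thus $x_i$ has a translate $y_i$
whose plane meets $K$. The points $y_i$ lie in a bounded set by Corollary
\ref{bounded}, and they are more than $6$ apart by \eqref{sep}. So there are only
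finitely many.

\medskip
The final family $\cP_n$ is locally finite, by Corollary \ref{bounded} and the
discreteness of $\G$. Every axis crosses one of its planes, so Proposition
\ref{classical} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{BJ}, $\delta_\G\le\mathfrak{D}_\G<1/50$. Hence \eqref{conv} holds,
and $\G$ is a classical Schottky group by Theorem \ref{main-1}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Beardon} A.~F. Beardon, \emph{The exponent of convergence of Poincar\'e
series}, Proc. London Math. Soc. (3) 18 (1968), 461--483.

\bibitem{BJ} C.~J. Bishop and P.~W. Jones, \emph{Hausdorff dimension and Kleinian
groups}, Acta Math. 179 (1997), 1--39.

\bibitem{CMW} C. Connell, D.~B. McReynolds and S. Wang, \emph{The natural flow and
the critical exponent}, arXiv:2302.12665.

\bibitem{Doyle} P.~G. Doyle, \emph{On the bass note of a Schottky group}, Acta
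Math. 160 (1988), 249--284.

\bibitem{Hou1} Y. Hou, \emph{Kleinian groups of small Hausdorff dimension are
classical Schottky groups. I}, Geom. Topol. 14 (2010), 473--519.

\bibitem{Hou2} Y. Hou, \emph{All finitely generated Kleinian groups of small
Hausdorff dimension are classical Schottky groups}, arXiv:1307.2677.

\bibitem{Hou3} Y. Hou, \emph{The classification of Kleinian groups of Hausdorff
dimensions at most one}, arXiv:1610.03046.

\bibitem{Hou4} Y. Hou, \emph{Higher dimensional Kleinian groups of small Hausdorff
dimension are classical Schottky groups II}, arXiv:2611.03335.

\bibitem{LW1} B. Liu and S. Wang, \emph{Discrete subgroups of small critical
exponent}, Geom. Topol. 27 (2023), 2347--2381.

\bibitem{LW2} B. Liu and S. Wang, \emph{Actions on $\mathrm{CAT}(-1)$ spaces with
critical exponent less than $1$}, arXiv:2608.18906.

\bibitem{Marden} A. Marden, \emph{Schottky groups and circles}, in: Contributions
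to Analysis, Academic Press, 1974, 273--278.

\bibitem{Patterson} S.~J. Patterson, \emph{The limit set of a Fuchsian group}, Acta
Math. 136 (1976), 241--273.

\bibitem{Paulin} F. Paulin, \emph{On the critical exponent of a discrete group of
hyperbolic isometries}, Differential Geom. Appl. 7 (1997), 231--236.

\bibitem{PS} R.~S. Phillips and P. Sarnak, \emph{The Laplacian for domains in
hyperbolic space and limit sets of Kleinian groups}, Acta Math. 155 (1985),
173--241.

\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Sullivan} D. Sullivan, \emph{The density at infinity of a discrete group
of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979), 171--202.

\end{thebibliography}
\end{document}
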